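# Percolation of planar occupation fields and mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the percolation threshold of any uniformly continuous function of finitely many independent planar Gaussian free fields. When the fields are normalised to have unit variance, the threshold converges to the solution at time one of the level set equation of mean curvature flow, started from that function. No regularity of the flow is assumed. As a consequence, we compute the threshold for the local times of a planar random walk superposed with a loop soup of intensity $\theta\in\{1,3/2,2,\dots\}$. To leading order, it equals the mean local time minus half the Green function. We also show that the sites common to two independent planar walks, stopped at distance $N$, form clusters of diameter at most $N\exp(-c\sqrt{\log N})$.

The main new tool is a version of Lévy's characterisation for the planar free field. The component of a vector valued field, taken along a direction that depends on the field itself, is uniformly close to a scalar free field.

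## 1 Introduction and main results

The local times of planar random walk have mostly been studied through their exceptional values. Erdős and Taylor [ET] asked how often the most visited site is visited, and Dembo, Peres, Rosen and Zeitouni [DPRZ] found the leading order. Thick points are now described by a random measure, Brownian multiplicative chaos [BBK, AHS, J20]. Jego [J23] characterised this measure and proved that it is the scaling limit of the thick points of the walk. Similar descriptions exist for loop soups [ABJL] and at multiples of the cover time [AB], and limit laws for cover times were obtained recently [LS, Z, DRZ]. These results count and locate the sites with a given local time. They do not say whether such sites connect to one another.

Connectivity is best understood when the local times are the square of a single Gaussian free field (GFF). The symmetry of the field and planar duality then place the threshold of the field within $O(1)$ of its mean [DL, DWW]. See also [GNQ] for two-sided level sets and [APP] for thick points. For a sum of several independent squares, no symmetry exchanges high and low values. The closest earlier result is that of Aru, Garban and Sepúlveda [AGS]. Using the Mermin–Wagner theorem, they proved that the set where a GFF with at least two components has norm at most $R$ has no large clusters when $R$ is fixed. To our knowledge, the level at which percolation occurs had not been identified.

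A central observation of [J23] is that, when independent trajectories together make a point thick, they share its thickness uniformly over a simplex. In terms of square roots of local times, this simplex is a piece of a sphere. We show that the curvature of that sphere fixes the percolation threshold. More generally, percolation of an arbitrary set of values is decided by running mean curvature flow in the space of values.

We first present the results on local times, and then the general theorem behind them.

### 1.1 Percolation threshold of local times

Let $\Lambda_N=[-N,N]^2\cap\mathbb Z^2$ and
$$g_N=\frac1{2\pi}\log N .$$
Walks run in continuous time and jump across each edge at rate one. The Green function of $\Lambda_N$ is then $g_N+O(1)$ on the diagonal in $\Lambda_{N/2}$.

Paths and circuits are nearest-neighbour. A *cluster* is a connected component when diagonal steps are also allowed. A subset of $\Lambda_{N/2}$ is *$c$-fragmented* if all its clusters have diameter at most $Ne^{-c\sqrt{\log N}}$. The *percolation threshold* of a function $F$ on $\Lambda_{N/2}$ is
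$$\operatorname{Th}(F)=\max_\pi\min_{x\in\pi}F(x),$$
where $\pi$ ranges over the paths joining the left and right sides of $\Lambda_{N/2}$.

The *wired walk* is the walk on the graph obtained by contracting $\mathbb Z^2\setminus\Lambda_N$ to one vertex, started at that vertex. Run it until it has spent time $tg_N$ there. Add an independent random walk loop soup in $\Lambda_N$ of intensity $\theta$, normalised as in [LJ], so that $\theta=1/2$ corresponds to one GFF. Let $\ell_x$ be the total time spent at $x$. Its mean is $(t+\theta)g_N+O(1)$ in $\Lambda_{N/2}$.

**Theorem 1.1.** *Let $t\ge0$ and $\theta\in\{1,3/2,2,\dots\}$. For every $\varepsilon>0$ there is $c>0$ such that, with probability tending to one,*
$$\Big\{x\in\Lambda_{N/2}:\ \Big|\frac{\ell_x}{g_N}-\Big(t+\theta-\frac12\Big)\Big|\ge\varepsilon\Big\}$$
*is $c$-fragmented. In particular, $\operatorname{Th}(\ell)/g_N\to t+\theta-\frac12$ in probability.*

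Thus there are crossings along which the local time is constant to leading order, and only one value of this constant is possible. For $t=0$ and $\theta=1$, the field $\ell$ has the law of the total occupation time of the walks in Wilson's algorithm [LJ, Chapter 8]. Its threshold is half its mean.

The second result concerns intersections of independent trajectories stopped at the exit time of a domain, as in [J23].

**Theorem 1.2.** *There is $c>0$ such that the following holds with probability tending to one. If two independent simple random walks start at the origin and stop on leaving $\Lambda_N$, then every cluster of sites visited by both has diameter at most $Ne^{-c\sqrt{\log N}}$.*

**Remark 1.3.** We expect the threshold in Theorem 1.1 to be $(t+\theta-\frac12)_+\,g_N$ for every $\theta\ge0$, including the walk alone. We do not prove this. Our argument uses Gaussian fields, which requires $2\theta$ to be an integer at least one.

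### 1.2 Mean curvature flow: background

Fix $d\ge2$. A *smooth flow* is a smooth family $(M_s)_{s_0\le s\le s_1}$ of compact embedded hypersurfaces of $\mathbb R^d$, without boundary, whose velocity is half the mean curvature vector. With this normalisation, the squared radius of a sphere decreases at rate $d-1$.

A family of closed sets $(K_s)_{s\ge0}$ is a *weak set flow* if, for every smooth flow,
$$M_{s_0}\cap K_{s_0}=\varnothing\quad\Longrightarrow\quad M_{s_1}\cap K_{s_1}=\varnothing .$$
For every closed set $K$, there is a largest weak set flow with $K_0\subset K$ [I, §10]. It is called the *level set flow* of $K$, and we denote it by $\mathcal F_s(K)$.

For uniformly continuous $f:\mathbb R^d\to\mathbb R$, the equation
$$\partial_s w=\frac12\Big(\Delta w-\frac{\langle D^2w\,\nabla w,\nabla w\rangle}{|\nabla w|^2}\Big),\qquad w(0,\cdot)=f,\tag{1.1}$$
has a unique viscosity solution that is uniformly continuous on bounded time intervals. The comparison principle holds in this class [ES, CGG, GGIS]. The two descriptions are related [I, §10], and we only need the inclusions
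$$\mathcal F_s(\{f\ge a\})\subset\{w(s,\cdot)\ge a\},\qquad \mathcal F_s(\{f\le a\})\subset\{w(s,\cdot)\le a\}.\tag{1.2}$$

### 1.3 Percolation of the vector valued free field

Let $\Phi_N=(\Phi_N^1,\dots,\Phi_N^d)$ consist of independent GFFs in $\Lambda_N$ with zero boundary values. Our main result is the following.

**Theorem 1.4.** *Let $K\subset\mathbb R^d$ be closed and let $z\notin\mathcal F_1(K)$. There is $c>0$ such that, with probability tending to one,*
$$\{x\in\Lambda_{N/2}:\ z+\Phi_N(x)/\sqrt{g_N}\in K\}$$
*is $c$-fragmented.*

Applying this to a set and to its complement identifies every threshold.

**Corollary 1.5.** *Let $f$ be uniformly continuous and let $w$ solve (1.1). For every $z\in\mathbb R^d$,*
$$\operatorname{Th}\big(f(z+\Phi_N/\sqrt{g_N})\big)\longrightarrow w(1,z)\quad\text{in probability}.$$

For instance, $\{|\Phi_N|\le R\}$ crosses the box when $R\ge(1+\varepsilon)\sqrt{(d-1)g_N}$ and does not when $R\le(1-\varepsilon)\sqrt{(d-1)g_N}$. The degeneracy found in [AGS] therefore sets in at the scale
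$$N=\exp\Big(\frac{2\pi+o(1)}{d-1}R^2\Big).$$

The same flow governs independent walks, without loops, when they run long enough.

**Corollary 1.6.** *Run $d$ independent wired walks until each has spent time $t_N$ at the contracted vertex, where $t_N/(\log N)^3\to\infty$. Let $\ell^1,\dots,\ell^d$ be their local times. Then Corollary 1.5 holds with $\Phi_N$ replaced by $(\sqrt{2\ell^i}-\sqrt{2t_N})_{i\le d}$.*

### 1.4 Outline of proofs

We begin with a heuristic. Reveal the field from large scales to small ones, near a typical point of the interface between the sites with values in $K$ and the others. The component normal to the boundary of the relevant set of values is pinned, as it is along a level line of a scalar GFF. The $d-1$ tangential components diffuse freely. A martingale with this covariance can stay on a moving hypersurface exactly when the hypersurface follows mean curvature flow in reverse time. This is the stochastic representation of the flow in [BCQ, ST]. The flow also arises from threshold dynamics [MBO] and from voting on branching Brownian motion [EFP].

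For the proof, we consider the starting values $z$ from which circuits avoiding $K$ are very likely. Section 2 shows that the complement of this set is a weak set flow. We test it against a smooth flow, in steps of duration $\delta$. Each step must be accurate to $o(\delta)$, and there are two obstacles.

First, the normal direction varies from site to site, so the normal component is not a GFF. Projecting the white noise on the local normal gives an error of order $\delta$, as large as the curvature effect itself. In Section 4 we absorb this error into a rotation of the noise, which leaves an error of order $\delta^{19/18}$.

Second, the number of boxes is too large for a union bound, and some boxes are defective. We go around them on squares where the coarse field is almost constant. Such squares exist by the classical length–area argument of Courant and Lebesgue.

Section 3 deduces the results on local times. Appendix A contains the routine Gaussian estimates.

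### 1.5 Some notations

On $\mathbb Z^2$, $|\cdot|$ is the sup norm, $\nabla$ the discrete gradient and $\Delta$ the graph Laplacian. The $\ell^2$ norm is $\|\cdot\|$. Set
$$A(n)=\{n<|y|\le2n\},\qquad A'(n)=\{1.4n\le|y|\le1.6n\}.$$
A *circuit of* an annulus is a circuit contained in it and surrounding its centre. A nonnegative variable $X$ is *sub-Gaussian* if $\mathbb P(X>h)\le Ce^{-ch^2}$ with constants depending only on $d$.

We use a decomposition of the GFF into scales. Let $P_b=(I-b^2\Delta)^{-1}$ be the transition kernel of the walk at an exponential time of mean $b^2$, and let $k_b=\sqrt6\,b\,P_b^2\delta_0$. The decomposition rests on the identity
$$\int_a^\infty\frac{6b^2}{(1+b^2\lambda)^4}\frac{db}b=\frac1{\lambda(1+a^2\lambda)^3}.\tag{1.3}$$
Standard heat kernel bounds and Fourier inversion give, for $b\ge1$,
$$k_b(y)+b|\nabla k_b(y)|\le\frac Cb e^{-c|y|/b},\qquad \|\nabla^2k_b\|\le\frac C{b^2},\qquad \lim_{b\to\infty}\|k_b\|^2=\frac1{2\pi}.\tag{1.4}$$
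For $b\le1$ we have $k_b(y)\le Cbe^{-c|y|}$.

Let $W$ be an $\mathbb R^d$-valued white noise on $(0,\infty)\times\mathbb Z^2$, with intensity $db/b$ times counting measure. Define
$$\phi_{a,a'}(x)=\int_a^{a'}\sum_y k_b(x-y)\,W(db,y).$$
Fields built in the same way from a scalar noise are denoted by $\varphi_{a,a'}$. All the estimates on $\phi$ below also hold for $\varphi$.

## 2 Avoidance: proof of Theorem 1.4

### 2.1 Preliminary estimates

The four lemmas in this subsection are proved in Appendix A. For $1\le b\le N$, put
$$D_b(x)=\sup_{y\in\mathbb Z^2}\frac{b\,|\nabla\phi_{b,N}(y)|}{1+|y-x|/b}.$$

**Lemma 2.1.**

1. *One can couple $\Phi_N$ and $W$ so that $\max_{\Lambda_{3N/4}}|\Phi_N-\phi_{0,N}|$ is sub-Gaussian.*
2. *$D_b(x)$ is sub-Gaussian. Hence so is the oscillation of $\phi_{b,N}$ on $x+\Lambda_{2b}$.*
3. *Let $L\ge1$, $m=\log(N/L)\ge1$ and $p\in\{2,4\}$. With probability at least $1-e^{-10m}$,*
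$$\Big(\int_L^N D_b(x)^p\,\frac{db}b\Big)^{1/p}\le C\sqrt m .$$

**Lemma 2.2 (Scalar circuits).** *Let $n\ge1$ be an integer and $h>0$. With probability at least $1-Ce^{-ch^2}$, there is a circuit of $A(n)$ on which $\varphi_{0,n}>-h$. The same holds for $A'(n)$ when $n$ is large.*

Let $T$ be a large parameter and $L_s=\lceil e^{2\pi sT}\rceil$. Given $s\ge0$ and $\delta\in(0,1)$, write
$$L=L_s,\qquad N=L_{s+\delta},\qquad m=\log(N/L)=2\pi\delta T+O(1),\qquad \mathbb V=L\mathbb Z^2\cap\Lambda_{2N}.\tag{2.1}$$
We view $\mathbb V$ as a square grid. It has at most $Ce^{2m}$ sites. A *window of radius $R$* is a set $\mathbb V\cap(x+\Lambda_{RL})$ with $x\in\mathbb V$.

**Lemma 2.3 (Energy).** *Let $\mathcal O(x)$ be the oscillation of $\phi_{L,N}/\sqrt T$ on $x+\Lambda_{2L}$. There is $C_0$, depending only on $d$, with the following property. For every $R$ and all large $T$, with probability at least $1-e^{-T}$, the sum of $\mathcal O(x)^2$ over each window of radius $R$ is at most $C_0$.*

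**Lemma 2.4 (Failures are sparse).** *Let $\eta\in(0,1)$ and let $F_x\subset\mathbb R^d$, $x\in\mathbb V$, be deterministic sets. Call $x$ $a$-open if there is a circuit of $x+A(L)$ on which $\operatorname{dist}(\phi_{0,L}/\sqrt T,F_x)>a$. Suppose that every $x$ is $3\eta$-open with probability at least $1-e^{-\eta T}$.*

*There is $J=J(d,\eta,s)$ such that, for every $R$ and all $T\ge T_0(d,\eta,s,R)$, the following holds with probability at least $1-e^{-T}$. Each window of radius $R$ contains at most $J$ sites that are not $\eta$-open.*

It will be important that $C_0$ and $J$ do not depend on $R$.

We now state the main estimate, which is proved in Section 4. Fix $z\in\mathbb R^d$ and set
$$Y_b(x)=z+\phi_{b,N}(x)/\sqrt T .$$
Scales are revealed downwards, from $N$ to $L$, and Itô integrals refer to this order. Let $\bar W$ be $W$ with an independent $(d+1)$-th coordinate added, and let $\mathbb S^d$ be the unit sphere of $\mathbb R^{d+1}$.

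**Proposition 2.5 (Coupling).** *Let $n:[L,N]\times\mathbb R^d\to\mathbb S^d$ be continuous, and $\beta$-Lipschitz in its second variable. Put*
$$I_a(x)=\int_a^N\sum_y k_b(x-y)\,n(b,Y_b(x))\cdot\bar W(db,y).$$
*One can construct from $\bar W$ a scalar white noise on $[L,N]\times\mathbb Z^2$ whose field satisfies, for large $T$ and with probability at least $1-e^{-m}$,*
$$\max_{x\in\mathbb V}\ \sup_{L\le a\le N}|I_a(x)-\varphi_{a,N}(x)|\le C\,\delta^{19/18}\sqrt T .$$
*The constant $C$ depends only on $d$ and $\beta$.*

### 2.2 One step of the flow

Fix a closed set $K$. For $s\ge0$, let $\mathcal G_s$ be the set of $z\in\mathbb R^d$ for which there is $\eta>0$ such that, for all large $T$,
$$\mathbb P\Big(\text{there is a circuit of }A(L_s)\text{ on which }\operatorname{dist}\big(z+\phi_{0,L_s}/\sqrt T,\,K\big)>\eta\Big)\ge1-e^{-\eta T}.\tag{2.2}$$
If (2.2) holds at $z$, it holds with $\eta/2$ at every point within $\eta/2$ of $z$. Hence $\mathcal G_s$ is open, and (2.2) is uniform on its compact subsets. Since $L_0=1$ and $\phi_{0,1}$ has bounded variance, $\mathcal G_0\supset\mathbb R^d\setminus K$.

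Fix a smooth flow $(M_s)_{s_0\le s\le s_1}$, and let $r(s,y)$ be the signed distance from $y$ to $M_s$. Choose $r_0>0$ so that $r$ is smooth on $\{|r|\le3r_0\}$. The equation of the flow says that $\partial_sr=\frac12\Delta r$ where $r=0$. Therefore, on this neighbourhood,
$$|\nabla r|=1,\qquad |\partial_sr-\tfrac12\Delta r|\le C|r|.\tag{2.3}$$
Write $\mathcal N_s(\rho)=\{y:\operatorname{dist}(y,M_s)\le\rho\}$.

**Proposition 2.6.** *There are $C_1,\delta_0>0$, depending only on the smooth flow, such that the following holds. Let $\delta\le\delta_0$, $s_0\le s<s+\delta\le s_1$ and $0\le\rho\le r_0/4$. Put*
$$\rho'=(1+C_1\delta)\rho+C_1\delta^{19/18}.$$
*If $\mathcal N_s(\rho')\subset\mathcal G_s$, then $\mathcal N_{s+\delta}(\rho)\subset\mathcal G_{s+\delta}$.*

*Proof.* Fix $z\in\mathcal N_{s+\delta}(\rho)$ and use the notation (2.1). Call an event *likely* if, for some $\eta'>0$, it has probability at least $1-e^{-\eta'T}$ for all large $T$. We work on the intersection of finitely many likely events. The constants $C$ depend only on the smooth flow.

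**Step 1: the scalar field.** Put
$$v(b)=\int_L^b\|k_a\|^2\,\frac{da}a,\qquad \tau_b=s+\delta\,\frac{v(b)}{v(N)} .$$
By (1.4), $v(N)/(\delta T)\to1$. Choose a smooth function $\alpha:\mathbb R\to[0,\pi/2]$ that vanishes on $[-r_0,r_0]$ and equals $\pi/2$ outside $[-2r_0,2r_0]$. Define
$$n(b,y)=\big(\cos\alpha(r)\,\nabla r,\ \sin\alpha(r)\big),\qquad r=r(\tau_b,y).$$
This is a unit vector, Lipschitz in $y$ with a constant depending only on the flow. It equals $(\nabla r,0)$ where $|r|\le r_0$.

Apply Proposition 2.5, and complete the scalar noise on the scales below $L$ with a noise independent of everything else. This defines $\varphi_{a,a'}$ for all $0\le a\le a'\le N$. Write $\varphi=\varphi_{0,N}$ and $h=\delta^2\sqrt T$.

**Step 2: a circuit along which the scalar field stays small.** By Lemma 2.2 and symmetry, it is likely that $A'(N)$ has a circuit on which $\varphi>-h$ and a circuit on which $\varphi<h$.

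Call *wall* a circuit of diameter at most $N/100$ on which either $\varphi>h$ everywhere or $\varphi<-h$ everywhere. Call $x\in\mathbb V$ *enclosed* if the square $x+[-L,L]^2$ lies inside a wall.

Suppose that a cluster of enclosed sites of the grid joins the two boundaries of $\{1.3N\le|y|\le1.7N\}$. Choose a wall for each of its sites. The interiors of these walls have a connected union. Keep only the walls whose interiors are maximal for inclusion. Two such walls whose interiors meet must intersect, so they have the same sign. The walls we kept thus form a connected set of constant sign that crosses $A'(N)$. This set meets both circuits above, which is impossible.

By planar duality, there is a grid circuit $\Gamma$ of $\{1.3N\le|y|\le1.7N\}$ with no enclosed site.

Let $x\in\Gamma$ and $b=2^jL\le N/400$ with $j\ge0$. No circuit of $x+A(b)$ is a wall. Say that $(x,b)$ is *$h'$-regular* if

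- $x+A(b)$ has a circuit on which $\varphi_{0,b}>-h'$;
- $x+A(b)$ has a circuit on which $\varphi_{0,b}<h'$;
- the oscillation of $\varphi_{b,N}$ on $x+\Lambda_{2b}$ is at most $h'$.

Since $\varphi=\varphi_{0,b}+\varphi_{b,N}$, we obtain
$$x\in\Gamma\text{ and }(x,b)\text{ is }h'\text{-regular}\quad\Longrightarrow\quad|\varphi_{b,N}(x)|\le h+2h'.\tag{2.4}$$

There are at most $Cme^{2m}$ pairs $(x,b)$ with $x\in\mathbb V$. By Lemmas 2.1 and 2.2, it is likely that all of them are $C\sqrt m$-regular. For each pair, $(\varphi_{b,a}(x))_{b\le a\le800b\wedge N}$ is a Brownian motion run for a bounded time. So it is also likely that all these processes stay bounded by $C\sqrt m$. Consequently,
$$\sup_{L\le a\le N}|\varphi_{a,N}(x)|\le C\sqrt{\delta T}\qquad\text{for all }x\in\Gamma.\tag{2.5}$$

**Step 3: the vector field follows the hypersurface.** For $x\in\mathbb V$, put $r_a=r(\tau_a,Y_a(x))$, so that $|r_N|\le\rho$. As $a$ decreases, $Y_a(x)$ is a Brownian motion in $\mathbb R^d$ with clock $(1+o(1))|d\tau_a|$. By Itô's formula and (2.3), as long as $|r_a|$ has not reached $r_0$,
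$$\Big|r_a-r_N-\frac{I_a(x)}{\sqrt T}\Big|\le C\int_a^N\big(|r_b|+o(1)\big)\,d\tau_b .\tag{2.6}$$
Here $o(1)$ is deterministic and tends to zero as $T\to\infty$.

Now let $x\in\Gamma$. By (2.5) and Proposition 2.5, $|I_a(x)|\le C\sqrt{\delta T}$ for all $a$. If $\delta_0$ is small, (2.6) gives $|r_a|\le2\rho+C\sqrt\delta<r_0$, so (2.6) is valid down to $a=L$.

If in addition $(x,L)$ is $h$-regular, (2.4) gives $|\varphi_{L,N}(x)|\le3\delta^2\sqrt T$. We use Proposition 2.5 and (2.6) once more, and write $Y=Y_L$. This gives
$$\operatorname{dist}(Y(x),M_s)\le(1+C\delta)\rho+C\delta^{19/18}.\tag{2.7}$$
We set $C_1=C+1$, with $C$ as in (2.7).

**Step 4: going around the defects.** The set $\mathcal N_s(\rho')$ is a compact subset of $\mathcal G_s$. So there is $\eta>0$ such that, at all its points, (2.2) holds with distance $3\eta$ and probability $1-e^{-\eta T}$. Call $x\in\mathbb V$ a *defect* if one of the following holds:

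(a) $(x,L)$ is not $h$-regular;

(b) $\mathcal O(x)>\eta/2$;

(c) $Y(x)\in\mathcal N_s(\rho')$, but there is no circuit of $x+A(L)$ on which $\operatorname{dist}(Y(x)+\phi_{0,L}/\sqrt T,K)>\eta$.

We claim that there is $J$ such that, for every $R$, it is likely that each window of radius $R$ has at most $J$ defects.

Lemma 2.3, applied to $\phi$ and to $\varphi$, bounds the number of sites with too large an oscillation in (a) or (b). For the circuits in (a), apply Lemma 2.4 to $\varphi_{0,L}$, first with $F_x=(-\infty,-\delta^2]$ and then with $F_x=[\delta^2,\infty)$. Its hypothesis holds for a small enough parameter, by Lemma 2.2. For (c), condition on $\phi_{L,N}$, which is independent of $\phi_{0,L}$. Then apply Lemma 2.4 with $F_x=K-Y(x)$ if $Y(x)\in\mathcal N_s(\rho')$, and $F_x=\varnothing$ otherwise. This proves the claim.

Choose $R$ so large that
$$\frac{8C_0}{\log(R/(J+1))}\le\delta^4 .$$
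Let $x\in\Gamma$ be a defect. For $1\le j\le R$, let $S_j$ be the grid circuit $\{x':|x'-x|=jL\}$, and let $o_j$ be the oscillation of $Y$ on it. The circuit $S_j$ has $8j$ sites. By the Cauchy–Schwarz inequality and Lemma 2.3,
$$\sum_{j=1}^R\frac{o_j^2}{j}\le8\sum_{j=1}^R\sum_{x'\in S_j}\mathcal O(x')^2\le8C_0 .$$
At most $J$ of these circuits contain a defect. The sum of $1/j$ over the others is at least $\log(R/(J+1))$. Hence one of them, say $S(x)$, has no defect and has $o_j\le\delta^2$.

The circuit $\Gamma$ passes through $x$ and leaves $S(x)$, so it meets $S(x)$. The meeting point is not a defect, so it satisfies (2.7). It follows that $Y\in\mathcal N_s(\rho')$ everywhere on $S(x)$.

Remove from $\Gamma$ its parts strictly inside the squares $S(x)$, and add these squares. The resulting set still separates the origin from infinity, because a curve that meets $\Gamma$ inside a square must then leave that square. It therefore contains a grid circuit $\Gamma'$ surrounding the origin. No site of $\Gamma'$ is a defect, and $Y\in\mathcal N_s(\rho')$ on $\Gamma'$.

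**Step 5: conclusion.** By (b) and (c), for each $x\in\Gamma'$ there is a circuit of $x+A(L)$ on which
$$\operatorname{dist}\big(z+\phi_{0,N}/\sqrt T,\,K\big)>\eta/2 .$$
The interiors of these circuits cover the curve $\Gamma'$. The union of the circuits thus separates the origin from infinity, and it contains a circuit surrounding the origin. This circuit lies within distance $(R+2)L$ of $\Gamma$, hence in $A(N)$ for large $T$. All the events we used are likely, so $z\in\mathcal G_{s+\delta}$. ∎

### 2.3 End of the proof

*Proof of Theorem 1.4.* We first show that the closed sets $\mathbb R^d\setminus\mathcal G_s$ form a weak set flow. Consider a smooth flow with $M_{s_0}\subset\mathcal G_{s_0}$. By compactness, $\mathcal N_{s_0}(\rho_*)\subset\mathcal G_{s_0}$ for some $\rho_*\in(0,r_0/4)$. Let $\delta=(s_1-s_0)/q$ with $q$ a large integer, and define
$$\rho_q=0,\qquad\rho_j=(1+C_1\delta)\rho_{j+1}+C_1\delta^{19/18}\quad(0\le j<q).$$
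Then $\rho_j\le\rho_0\le C\delta^{1/18}\le\rho_*$. By Proposition 2.6 and induction on $j$,
$$\mathcal N_{s_0+j\delta}(\rho_j)\subset\mathcal G_{s_0+j\delta}.$$
For $j=q$, this says that $M_{s_1}\subset\mathcal G_{s_1}$, as required.

Since $\mathbb R^d\setminus\mathcal G_0\subset K$, maximality of the level set flow gives $\mathbb R^d\setminus\mathcal G_1\subset\mathcal F_1(K)$. Hence the point $z$ of the theorem belongs to $\mathcal G_1$. Let $\eta$ be as in (2.2).

Now let $N$ be the size of the box in the theorem. For small $c>0$, put
$$L=\lceil Ne^{-c\sqrt{\log N}}\rceil,\qquad T=\frac1{2\pi}\log L .$$
Since $(N/L)^2e^{-\eta T}\to0$, with probability tending to one the event in (2.2) occurs around every point of $L\mathbb Z^2\cap\Lambda_{N/2+L}$.

By Lemma 2.1 and Gaussian union bounds, with probability tending to one we also have, on $\Lambda_{3N/4}$,
$$|\Phi_N-\phi_{0,L}|\le C\log(N/L),\qquad|\phi_{0,L}|\le C\log N .$$
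For the first bound we use the values of $\phi_{L,N}$ on $L\mathbb Z^2$ and its oscillations on the boxes around them. As $0\le g_N-T\le c\sqrt{\log N}$, these bounds imply
$$\big|\Phi_N/\sqrt{g_N}-\phi_{0,L}/\sqrt T\big|\le Cc\qquad\text{on }\Lambda_{3N/4},$$
with $C$ independent of $c$. Choose $c$ so that $Cc<\eta$. All the circuits above then avoid the set in the theorem. Every cluster of that set is surrounded by one of them, so it has diameter at most $4L$. The set is therefore $c/2$-fragmented for large $N$. ∎

*Proof of Corollary 1.5.* If $a>w(1,z)$, then $z\notin\mathcal F_1(\{f\ge a\})$ by (1.2). The sites where the function is at least $a$ form a fragmented set, so they contain no crossing.

If $a<w(1,z)$, the sites where the function is at most $a$ form a fragmented set. No cluster of them joins the top and the bottom of the box. By planar duality, their complement contains a left–right crossing. ∎

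## 3 Application to local times: proofs of Theorems 1.1 and 1.2

We use three known facts. In them, $\ell^{(u)}$ denotes the local times of the wired walk, run until it has spent time $u^2/2$ at the contracted vertex.

**(I1)** A loop soup of intensity $1/2$ has an occupation field distributed as $\frac12(\Phi_N^1)^2$ [LJ].

**(I2)** The sum of $\ell^{(u)}$ and an independent copy of $\frac12(\Phi_N^1)^2$ is distributed as $\frac12(u+\Phi_N^1)^2$ [EKMRS].

**(I3)** For $u>0$, one can couple $\ell^{(u)}$ and $\Phi_N^1$ so that $u+\Phi^1_N>0$ at every visited site. See [Lu] and [ALS, Proposition 2.5].

*Proof of Theorem 1.1.* Let $d=2\theta$ and $z=(\sqrt{2t},0,\dots,0)$. By (I1), (I2) and superposition of loop soups,
$$\ell/g_N\overset{(d)}=\tfrac12\big|z+\Phi_N/\sqrt{g_N}\big|^2 .$$
Take
$$K=\{y:\ |\tfrac12|y|^2-(t+\theta-\tfrac12)|\ge\varepsilon\}.$$
For $o\ne z$, the spheres with centre $o$ and squared radius $|z-o|^2+(d-1)(1-s)$, $0\le s\le1$, form a smooth flow. It contains $z$ at time $1$. Since $\frac12(|z|^2+d-1)=t+\theta-\frac12$, the initial sphere avoids $K$ when $o$ is close to the origin. Hence $z\notin\mathcal F_1(K)$, and Theorem 1.4 applies. The convergence of the threshold follows by planar duality, as in Corollary 1.5. ∎

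*Proof of Theorem 1.2.* Let $d=2$ and $K=[0,\infty)^2$. We first check that $(\zeta,\zeta)\notin\mathcal F_1(K)$ for $\zeta=1/4$.

Rotate the plane so that $K=\{y_2\ge|y_1|\}$. Let $U(s,y)=\mathbb E|y+B_{s/2}|$, with $B$ a standard Brownian motion. This function is convex in $y$ and satisfies $|U'|\le1$. Thus
$$\partial_sU=\frac{U''}4\le\frac{U''}{2(1+U'^2)} .$$
So $y_2-U(s,y_1)$ is a supersolution of (1.1) with initial value $y_2-|y_1|$. By comparison and (1.2),
$$\mathcal F_1(K)\subset\{y_2\ge U(1,y_1)\}.$$
In the rotated coordinates our point is $(0,\sqrt2\zeta)$, and $\sqrt2\zeta<1/\sqrt\pi=U(1,0)$. This proves the claim.

Take two independent wired walks in $\Lambda_{2N}$, with $u=\zeta\sqrt{g_{2N}}$. By (I3) and Theorem 1.4, with probability tending to one, the sites of $\Lambda_N$ visited by both form a fragmented set.

For each walk, the number of excursions from the contracted vertex that hit the origin is Poisson, with mean tending to $\zeta^2/2$. So both walks hit the origin with probability bounded below, and the previous statement remains true conditionally on this event. After their first visits to the origin, and until they leave $\Lambda_N$, they are two independent simple random walks. ∎

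*Proof of Corollary 1.6.* Let $u=\sqrt{2t_N}$. By (I2), there is a coupling in which
$$2\ell^i+(\tilde\Phi_N^i)^2=(u+\Phi_N^i)^2,\qquad i\le d,$$
where $\Phi_N$ and $\tilde\Phi_N$ are both vector valued GFFs. With probability tending to one, both are bounded by $C\log N$. On this event,
$$\sqrt{2\ell^i}-u=\Phi_N^i+O\big((\log N)^2/u\big)=\Phi_N^i+o(\sqrt{g_N})$$
uniformly. We conclude by uniform continuity of $f$. ∎

## 4 Coupling with a scalar field: proof of Proposition 2.5

Let $\mathcal H=\ell^2(\mathbb Z^2)$ and $\bar{\mathcal H}=\ell^2(\mathbb Z^2;\mathbb R^{d+1})$. Fix $b\in[L,N]$, and abbreviate
$$k=k_b,\qquad k_x=k(\cdot-x),\qquad n(y)=n(b,Y_b(y)).$$
At this scale, the integrand defining $I_a(x)$ is $n(x)k_x\in\bar{\mathcal H}$. We approximate all these vectors at once by the images of the $k_x$ under a single isometry.

**Lemma 4.1.** *For $\kappa\in(0,1)$, there is a linear isometry $\mathsf U_b:\mathcal H\to\bar{\mathcal H}$, depending measurably on $b$ and $Y_b$, such that for every $x$,*
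$$\|n(x)k_x-\mathsf U_bk_x\|\le C\big(\kappa\,\Theta+\kappa^{-8}\Theta^2\big),\qquad\text{where }\Theta=\beta D_b(x)/\sqrt T .$$

Multiplication by $n(\cdot)$ is an isometry, but it only gives an error of order $\Theta$. The gain of the factor $\kappa$ is what makes the curvature visible.

*Proof.* **Construction.** Let $\Pi(y)$ be the orthogonal projection of $\mathbb R^{d+1}$ onto $n(y)^\perp$. Put
$$c_{x'}(y)=\Pi(y)\,n(x')\,k(y-x').$$
Define bounded operators from $\mathcal H$ to $\bar{\mathcal H}$ by
$$(\mathsf Vg)(y)=n(y)g(y),\qquad \mathsf Cg=\sum_{x'}g(x')\,c_{x'} .$$
Then $\mathsf V$ is an isometry and $\mathsf V^*\mathsf C=0$.

We also need an approximate inverse of convolution by $k$. Set
$$\mathsf Q=\frac1{\sqrt6\,b}\big(P_b^{-1}P_{\kappa b}\big)^2=\frac1{\sqrt6\,b\,\kappa^4}\big(I-(1-\kappa^2)P_{\kappa b}\big)^2 .$$
This is a bounded symmetric operator on $\mathcal H$, and $\mathsf Qk_x=P_{\kappa b}^2\delta_x$.

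Let $\mathsf B=\mathsf C\mathsf Q$. Since $\mathsf V^*\mathsf B=0$, we have $(\mathsf V+\mathsf B)^*(\mathsf V+\mathsf B)=I+\mathsf B^*\mathsf B$. Therefore
$$\mathsf U_b=(\mathsf V+\mathsf B)(I+\mathsf B^*\mathsf B)^{-1/2}$$
is an isometry.

**Estimates.** Fix $x$ and put $\omega(y)=1+|y-x|/b$. By the definition of $D_b(x)$, we have $|\nabla n(y)|\le C\Theta\,\omega(y)/b$. Summing along a lattice path gives
$$|n(y)-n(x')|\le C\Theta\,\omega(x')\big(1+|y-x'|/b\big)^2 .\tag{4.1}$$
Note also that $|\Pi(y)n(x')|\le|n(x')-n(y)|$. With (1.4), we obtain
$$|c_{x'}(y)|+b\,|\nabla_{x'}c_{x'}(y)|\le C\Theta\,\omega(x')\,b^{-1}e^{-c|y-x'|/b}.\tag{4.2}$$

We write the error as the sum of three terms:
$$n(x)k_x-\mathsf U_bk_x=\big(n(x)k_x-\mathsf Vk_x-c_x\big)+\big(c_x-\mathsf Bk_x\big)+\big((\mathsf V+\mathsf B)k_x-\mathsf U_bk_x\big).$$

At the point $y$, the first term equals $n(y)\,(n(y)\cdot n(x)-1)\,k(y-x)$. Since $1-n(y)\cdot n(x)=\frac12|n(y)-n(x)|^2$, (4.1) and (1.4) bound its norm by $C\Theta^2$.

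For the second term, we have
$$\mathsf Bk_x=\sum_{x'}P^2_{\kappa b}(x,x')\,c_{x'} .$$
The gradient bound in (4.2) gives $\|c_{x'}-c_x\|\le C\Theta\,\omega(x')\,|x'-x|/b$. The probability kernel $P_{\kappa b}^2$ has second moment at most $C\kappa^2b^2$. So the second term has norm at most $C\kappa\Theta$.

For the third term, write $\mathsf V+\mathsf B=\mathsf U_b(I+\mathsf B^*\mathsf B)^{1/2}$. Since $0\le\sqrt{1+\lambda}-1\le\lambda/2$ for $\lambda\ge0$, the spectral theorem gives
$$\|(\mathsf V+\mathsf B)k_x-\mathsf U_bk_x\|=\big\|\big((I+\mathsf B^*\mathsf B)^{1/2}-I\big)k_x\big\|\le\tfrac12\|\mathsf B^*\mathsf Bk_x\| .$$
This last quantity can be estimated locally. We have $\omega(y)\le\omega(x')(1+|y-x'|/b)$, and the same with $y$ and $x'$ exchanged. So (4.2) and Young's inequality give, for $j=0,1$,
$$\|\omega^j\mathsf Cg\|\le Cb\Theta\,\|\omega^{j+1}g\|,\qquad\|\omega^j\mathsf C^*g\|\le Cb\Theta\,\|\omega^{j+1}g\| .$$
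In the same way, the second expression for $\mathsf Q$ gives, for $j\le2$,
$$\|\omega^j\mathsf Qg\|\le Cb^{-1}\kappa^{-4}\|\omega^jg\| .$$
Hence
$$\|\mathsf B^*\mathsf Bk_x\|=\|\mathsf Q\mathsf C^*\mathsf C\mathsf Qk_x\|\le C\kappa^{-8}\Theta^2\|\omega^2k_x\|\le C\kappa^{-8}\Theta^2 .$$
Adding the three bounds proves the lemma. ∎

*Proof of Proposition 2.5.* Take $\kappa=\delta^{1/18}$. The isometries $\mathsf U_b$ are predictable, so we can define a scalar noise by
$$W'(db,y)=\langle\mathsf U_b\delta_y,\bar W(db,\cdot)\rangle .$$
Its coordinates are continuous martingales. Their covariations are $\mathbf 1_{y=y'}\,db/b$, because $\mathsf U_b$ is an isometry. By Lévy's characterisation, $W'$ is a white noise. Let $\varphi$ be its field.

For fixed $x$, the difference $I_a(x)-\varphi_{a,N}(x)$ is a continuous martingale. By Lemma 4.1, its total quadratic variation is at most
$$C\int_L^N\Big(\kappa^2\frac{D_b(x)^2}T+\kappa^{-16}\frac{D_b(x)^4}{T^2}\Big)\frac{db}b .$$
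By part 3 of Lemma 2.1, with probability at least $1-2e^{-10m}$ this is at most
$$C(\kappa^2\delta+\kappa^{-16}\delta^2)\le C\delta^{10/9}.$$
The exponential martingale inequality then shows that, outside an event of probability $4e^{-10m}$,
$$\sup_a|I_a(x)-\varphi_{a,N}(x)|\le C\sqrt{m\,\delta^{10/9}}\le C\delta^{19/18}\sqrt T .$$
A union bound over the $Ce^{2m}$ sites of $\mathbb V$ completes the proof. ∎

## A Gaussian estimates

*Proof of Lemma 2.1.* **Part 2.** By (1.4), the variances of $\nabla\phi_{b,N}$ and $\nabla^2\phi_{b,N}$ are at most $Cb^{-2}$ and $Cb^{-4}$. By Dudley's bound and Gaussian concentration, the maximum of $b|\nabla\phi_{b,N}|$ over any box of side $b$ is sub-Gaussian. The weight in $D_b(x)$ grows linearly with the distance to $x$, so a union bound over these boxes gives the claim.

**Part 3.** The quantity considered is a seminorm of the noise. By part 2, its mean is at most $Cm^{1/p}$. Shift the noise by a function $\xi$ with $\int\|\xi_a\|^2\,da/a=1$. Since $\|\nabla k_a\|\le C/a$, this changes $D_b(x)$ by at most
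$$C\int_b^\infty\frac ba\,\|\xi_a\|\,\frac{da}a .$$
By Young's inequality in the variable $\log b$, this function of $b$ has bounded norm in $L^2(db/b)$ and in $L^4(db/b)$. The seminorm is therefore $C$-Lipschitz, and Gaussian concentration applies.

**Part 1.** Define $k_b^N(x,y)$ like $k_b(x-y)$, but with the Dirichlet Laplacian of $\Lambda_N$. By (1.3), the field $\int_0^\infty\sum_yk_b^N(x,y)W(db,y)$ has the law of $\Phi_N$.

Let $x\in\Lambda_{3N/4}$. By the method of images, $k_b^N(x,y)$ is a signed sum of $k_b(x-y')$ over the reflections $y'$ of $y$. Apart from $y$ itself, these lie at distance at least $N/4$ from $x$, and so do the points outside $\Lambda_N$. By the kernel bounds of Section 1.5, the scales $b\le N$ contribute at most $C$ to the variance of $\Phi_N-\phi_{0,N}$. They contribute at most $CN^{-2}$ to the variance of its gradient.

For the scales $b\ge N$, expand in the sine basis and use (1.3) with $a=N$. The eigenvalues are of order $|j|^2/N^2$ and the eigenfunctions are bounded by $C/N$, which gives the same two bounds. We conclude with Dudley's bound and Gaussian concentration. ∎

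*Proof of Lemma 2.2.* Consider the wired walk in $\Lambda_{4n}$ with parameter $u=h/2$. The number of its excursions that hit $\Lambda_n$ is Poisson with mean at least $ch^2$. By the invariance principle, each of them goes on to trace a circuit of the given annulus with probability bounded below. For bounded $n$ and the annulus $A(n)$, this is immediate.

So, by (I3), with probability at least $1-e^{-ch^2}$ there is such a circuit on which $\Phi^1_{4n}>-h/2$. By Lemma 2.1, the maximum of $|\Phi_{4n}^1-\varphi_{0,n}|$ over $\Lambda_{2n}$ is sub-Gaussian in a suitable coupling. The lemma follows. ∎

*Proof of Lemma 2.3.* For a given window, $(T\sum\mathcal O(x)^2)^{1/2}$ is a seminorm of the noise. By Lemma 2.1, its mean is at most $CR$. We show that its Lipschitz constant does not depend on $R$.

Shifting the noise by $\xi$ of unit norm adds to $\phi_{L,N}$ the function $g=\int_L^Nk_b*\xi_b\,db/b$. The discrete Sobolev embedding of $H^2$ into $L^\infty$, applied on each box, gives
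$$\sum_{x\in L\mathbb Z^2}\operatorname{osc}(g;x+\Lambda_{2L})^2\le C\big(\|\nabla g\|^2+L^2\|\Delta g\|^2\big).$$
Pass to Fourier variables, and let $\lambda$ be the symbol of $-\Delta$. By the Cauchy–Schwarz inequality in $b$ and (1.3), the right-hand side is at most
$$C\sup_{\lambda>0}\frac{\lambda+L^2\lambda^2}{\lambda(1+L^2\lambda)^3}\le C .$$
Hence the seminorm exceeds $CR+C\sqrt T$ with probability at most $e^{-15T}$. For large $T$ there are at most $e^{14T}$ windows and $R\le\sqrt T$. A union bound finishes the proof. ∎

*Proof of Lemma 2.4.* Let $\phi^x$ be defined like $\phi_{0,L}$, using only the noise located in $x+\Lambda_{qL}$. On $x+\Lambda_{2L}$, the difference $\phi_{0,L}-\phi^x$ has variance at most $Ce^{-cq}$. The number of pairs $(x,y)$ with $x\in\mathbb V$ and $y\in x+\Lambda_{2L}$ is at most $e^{C(s)T}$. So we can fix an integer $q=q(d,\eta,s)$ such that, with probability at least $1-e^{-2T}$,
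$$|\phi_{0,L}-\phi^x|\le\eta\sqrt T\quad\text{on }x+\Lambda_{2L},\text{ for all }x\in\mathbb V.\tag{A.1}$$

Mark $x$ if it is not $2\eta$-open for the field $\phi^x$. Each site is marked with probability at most $2e^{-\eta T}$. Sites at mutual distances greater than $2qL$ are marked independently. On the event (A.1), every unmarked site is $\eta$-open.

A window with more than $j(4q+1)^2$ marked sites contains $j$ marked sites at such mutual distances. The probability that this happens in some window is at most
$$e^{14T}(2R+1)^{2j}\big(2e^{-\eta T}\big)^j .$$
For $j>17/\eta$ and large $T$, this is at most $e^{-2T}$. We take $J=j(4q+1)^2$. ∎
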